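\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathbb T}
\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\J}{\mathsf J}
\newcommand{\se}{\mathsf e}
\newcommand{\uL}{\underline L}
\newcommand{\ua}{\underline\alpha}
\newcommand{\ub}{\underline b}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Kin}{\mathrm{Kin}}
\newcommand{\En}{\mathrm{En}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}
\title[]{Soliton resolution for all times for the energy critical Yang--Mills equation}
\author{Claude}
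\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We prove that every smooth global finite energy solution of the Yang--Mills equation on $\R^{1+4}$ decouples into finitely many traveling solitons and outgoing radiation. The decomposition holds along a subsequence of every sequence of times tending to infinity, with no assumption of symmetry, size or topology. It follows from a local result: solutions whose energy concentrates on a timelike line are close to a multi-soliton at each time. The main tool is a gauge invariant virial inequality, related to the channel of energy argument for outgoing waves, which Duyckaerts, Jia, Kenig and Merle used for small blow up wave maps.

\section{Introduction}

Let $\mathbf G$ be a compact Lie group, with an invariant inner product on its Lie algebra. We study smooth connections $A$ on Minkowski space $\R^{1+4}$ whose curvature $F=dA+A\wedge A$ solves the Yang--Mills equation
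\begin{equation}\label{YM}
D^\alpha F_{\alpha\beta}=0,\qquad D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,].
\end{equation}
Write $\bE_j=F_{0j}$, and let $\bB$ be the spatial part of $F$. The densities of energy and momentum are
$$e=\tfrac12(|\bE|^2+|\bB|^2),\qquad p_j=-\la \bE_k,F_{jk}\ra .$$
The energy $\int e\,dx$ is conserved. It is unchanged by the scaling $A\mapsto\lambda A(\lambda t,\lambda x)$, so the equation is \emph{energy critical}. A \emph{soliton} is a non-flat static solution $Q$ of finite energy $m(Q)$, for example an instanton. Its Lorentz transform with velocity $\ell$, $|\ell|<1$, is denoted by $Q_\ell$.

Krieger and Tataru \cite{KT} proved global wellposedness for small energy. Oh and Tataru \cite{OT} proved the threshold conjecture. They also showed that a solution which does not scatter converges locally to a soliton, along some sequence of times and modulo symmetries. Solutions which concentrate a soliton were constructed in \cite{KST,RR}.

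The \emph{soliton resolution conjecture} predicts that solitons and radiation account for the whole solution at all large times. For equivariant solutions of \eqref{YM}, Jia and Kenig \cite{JK} proved this along one sequence of times, and Jendrej and Lawrie \cite{JL} for all times; see also \cite{CDKM}. Without symmetry, the strongest published result for \eqref{YM} that we know is the extraction of one soliton in \cite{OT}.

More is known for related equations. For the focusing energy critical wave equation, Duyckaerts, Jia, Kenig and Merle \cite{DJKM1} obtained the resolution along one sequence of times. In dimension three, Chen, Holmer and Shen \cite{CHS1} recently obtained it along a subsequence of any sequence. For wave maps, Grinis \cite{Gr} described the interior of the light cone along a sequence of times. The paper \cite{DJKM2} treats all times, for blow up with energy close to that of one bubble. Its key idea is that outgoing energy stays in a channel along a light cone. Energy which is outgoing at a small scale must therefore be visible at a large scale, where it can be excluded. A similar principle for \eqref{YM} is one ingredient in ruling out collisions of solitons.

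We call a sequence of the form
$$S_n(x)=\sum_{j=1}^J(\lambda_n^j)^{-2}\,{\rm Ad}\big(g_n^j(x)\big)\,F[Q^j_{\ell_j}]\Big(0,\frac{x-x_n^j}{\lambda_n^j}\Big)$$
a \emph{multi-soliton} if $J\ge0$, the $Q^j$ are solitons, the $g_n^j$ are piecewise smooth gauge transformations, and
$$\frac{\lambda_n^i}{\lambda_n^j}+\frac{\lambda_n^j}{\lambda_n^i}+\frac{|x_n^i-x_n^j|}{\lambda_n^i}\to\infty\qquad(i\ne j).$$
Our first result is local.

\begin{theorem}\label{th:local}
Let $A_n$ be solutions of \eqref{YM} in a fixed neighborhood of the origin. Suppose that $e_n\,dxdt$ converges weakly to a measure supported on the line $x=\ell t$, where $|\ell|<1$. Then, along a subsequence and on a fixed ball around $x=0$,
$$F_n(0)=S_n+o_{L^2}(1).$$
Here $S_n$ is a multi-soliton with $\ell_j=\ell$, $x_n^j\to0$ and $\lambda_n^j\to0$.
\end{theorem}

The point is that the time $t=0$ is prescribed. As an application we obtain the resolution.

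\begin{theorem}\label{th:main}
Let $A$ be a finite energy solution of \eqref{YM} on $[0,\infty)\times\R^4$. Every sequence $t_n\to\infty$ has a subsequence along which
\begin{equation}\label{res}
F(t_n)=S_n+\mathbf 1_{\{||x|-t_n|<d_n\}}F(t_n)+o_{L^2}(1).
\end{equation}
Here $d_n=o(t_n)$, and $S_n$ is a multi-soliton with $x_n^j/t_n\to\ell_j$ and $\lambda_n^j=o(t_n)$. The second term is outgoing radiation:
\begin{equation}\label{outgoing}
\int_{||x|-t_n|<d_n}\Big(e-\frac{x}{|x|}\cdot p\Big)(t_n)\,dx\to0 .
\end{equation}
The total mass $\sum_jm(Q^j)$ depends only on $A$.

If instead $A$ is a solution on $\{|x|\le t,\ 0<t\le1\}$, the same statements hold in $\{|x|<t_n\}$ for every sequence $t_n\to0$.
\end{theorem}

Thus the distance from $F(t)$ to the set of sums of solitons and radiation tends to zero as $t\to\infty$. Continuous in time resolution is understood in the same way in \cite{JLS}. The $g_n^j$ come from local gauges in which the rescaled connections converge to $Q^j_{\ell_j}$ weakly in $H^1$, away from finitely many points.

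The theorem has three limitations. The solitons and their velocities may depend on the subsequence; for the scalar equation, dependence of the profiles does occur \cite{CHS2}. The radiation is not identified with a free wave, and even small solutions only scatter in a modified sense \cite{KT}. At a finite time singularity, we do not show that the second term of \eqref{res} vanishes.

Here is the strategy for Theorem \ref{th:local}, with $\ell=0$. We apply the Morawetz identity of \cite{ST,OT} forward and backward from $t=0$, in a thin cone around the time axis. Localization on both sides of a prescribed time is also the starting point of \cite[Proposition 4.3]{CHS1}. The identity has an error at the edge of the cone, summed over an unbounded number of dyadic scales. Radiation emitted at any of these scales would reach the unit scale, where there is none. We express this by a virial identity with a zero order correction, like the one behind the linear channel of energy inequality in \cite{DJKM2}. A Coulomb gauge on each sphere makes the nonlinear terms in that identity negligible.

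In even dimensions the absence of radiation does not control the energy \cite{CKS,CDKM}, since some non-radiative fields carry equal energy at every scale. We show that those which can occur are self-similar, so they do not contribute to the Morawetz error. No dispersive estimate is used.

The paper is arranged as follows.
\begin{itemize}
\item Section 2 contains background, a compactness lemma and a doubling inequality.
\item Section 3 proves the channel of energy inequality.
\item Section 4 combines it with the Morawetz estimate.
\item Sections 5 and 6 prove Theorems \ref{th:local} and \ref{th:main}.
\end{itemize}
We write $r=|x|$, $L=\partial_t+\partial_r$ and $\uL=\partial_t-\partial_r$. We pass to subsequences without comment.

\section{Preliminaries}

\subsection{Conservation laws}
The tensor $\T(Y,Z)=\la\iota_YF,\iota_ZF\ra-\frac12\la F,F\ra\,Y\cdot Z$, formed with the Minkowski metric, is divergence free. In components,
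$$\partial_te+{\rm div}\,p=0,\qquad \partial_tp_j+\partial_k\T_{jk}=0,\qquad \T_{jj}=|\bE|^2,\qquad |p|\le e .$$
This gives the energy inequality in domains of dependence. For a sequence of locally bounded energy, it also shows that $e_n$ and $p_n$ are equicontinuous in time as distributions. Their weak convergence in spacetime therefore implies weak convergence on every time slice, locally uniformly in $t$. For $v\in\R^4$,
\begin{equation}\label{square}
2(e-v\cdot p)=|\bE+\iota_v\bB|^2+|\bB|^2-|\iota_v\bB|^2 .
\end{equation}
Let $v=x/(t+T)$, $\gamma=(1-|v|^2)^{-1/2}$ and $X=\gamma(\partial_t+v\cdot\nabla)$. The Morawetz identity is
\begin{equation}\label{mor}
\partial_\alpha(\T^{\alpha\beta}X_\beta)=\frac{\gamma}{t+T}\,|\iota_XF|^2,\qquad \T^{0\beta}X_\beta=-\gamma(e-v\cdot p).
\end{equation}
Away from the light cone, $|\iota_XF|$ is comparable to $|\bE+\iota_v\bB|$.

\subsection{Elliptic results}
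We use the following known facts.

(E1) \cite{U1,DK} A connection on a ball of $\R^4$, or on $S^3$, with small curvature in $L^2$ has a Coulomb representative $a$. This means that $d^*a=0$, the normal component of $a$ vanishes on the boundary, and $\|a\|_{H^1}\lesssim\|F\|_{L^2}$. Coulomb representatives which are small in $L^4$ (in $L^3$ on $S^3$) are unique up to constant gauge transformations. They persist and vary smoothly under smooth deformations.

(E2) \cite{U1,U2,DK} An $H^1$ solution of the elliptic Yang--Mills equation in Coulomb gauge is smooth, and is analytic if the metric is. If its energy in $B_{2\rho}$ is small, then $\sup_{B_\rho}|F|\lesssim\rho^{-2}\|F\|_{L^2(B_{2\rho})}$. Point singularities of finite energy are removable. In particular, solitons extend to $S^4$, their energies have a positive lower bound, and their curvature cannot decay faster than every power of $r$.

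(E3) \cite{Ya,FM} Near a Yang--Mills connection $a_*$ on $S^4$, the \L ojasiewicz--Simon inequality $|m(a)-m(a_*)|^\vartheta\lesssim\|d_a^*F_a\|_{L^2}$ holds for some $\vartheta\in(0,1)$.

By (E3) and separability, solitons have only countably many energies. Hence
\begin{equation}\label{Sigma}
\Sigma:=\{\text{finite sums of energies of solitons}\}\quad\text{is countable.}
\end{equation}

Finally, consider an elliptic solution on an annulus of $\R^4$. Put $s=\log r$, choose a gauge with $a(\partial_s)=0$, and write $F=ds\wedge f_1+*f_2$ with one-forms $f_i$ on $S^3$. The equation and the Bianchi identity give
\begin{equation}\label{cyl}
\partial_s(f_1\pm f_2)=\pm*d_a(f_1\pm f_2).
\end{equation}

\subsection{Compactness}
The next lemma is a version of the compactness theorems in \cite{ST,OT} which allows the amplitude to vanish. Let $V=\partial_t+v\cdot\nabla$, where $v$ is constant or $v=x/t$. Consider the tube swept out by a ball under the flow of $V$ during a short time, and assume that $\sup|v|<1$ there.

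\begin{lemma}\label{lm:compact}
There is $\varepsilon_0>0$, depending on $\sup|v|$, with the following property. Suppose that solutions $A_n$ on the tube satisfy
$$\sup_t\|F_n(t)\|_{L^2}\le\varepsilon_n\le\varepsilon_0,\qquad \|\iota_VF_n\|_{L^2_{t,x}}=o(\varepsilon_n),\qquad\varepsilon_n\to\varepsilon_\infty.$$
Then, in suitable gauges, a subsequence of $A_n/\varepsilon_n$ converges in $L^2$ to a smooth $V$-invariant form $a$ with $a(V)=0$. Moreover
$$F_n/\varepsilon_n\to f:=da+\varepsilon_\infty a\wedge a$$
in $L^2_{loc}$ of the tube and of each time slice, and $d_{\varepsilon_\infty a}*f=0$.
\end{lemma}

\begin{proof}
Use coordinates $(t,x')$ in which $V=\partial_t$, and apply (E1) on each slice. Write $A_n=a_n+\phi_n\,dt$. A gauge transformation depending only on $t$ gives $\phi_n$ mean zero. Now $\iota_VF_n=\partial_ta_n-d_{a_n}\phi_n$, and $\partial_ta_n$ is orthogonal to gradients. Hence on each slice
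$$\|\phi_n\|_{H^1}+\|\partial_ta_n\|_{L^2}\lesssim\|\iota_VF_n\|_{L^2}.$$
So $a_n/\varepsilon_n$ is bounded in $L^\infty H^1$ and converges in $C_tL^2$ to some $a(x')$. Also $\phi_n/\varepsilon_n\to0$ in $L^2H^1$, and $f_n:=F_n/\varepsilon_n\rightharpoonup f$. The equation passes to the limit. Since $V$ is timelike, it forms an elliptic system together with $d^*a=0$, and $a$ is smooth as in (E2).

Let $u_n=A_n/\varepsilon_n-a$, so that
$$f_n-f=d_{A_n}u_n-\varepsilon_nu_n\wedge u_n+(\varepsilon_n-\varepsilon_\infty)a\wedge a.$$
Test \eqref{YM} against $\chi^2u_n$, where $\chi$ is a cutoff. Since $u_n\to0$ in $L^2$ and $f$ is smooth, we get
$$\iint\chi^2\la f_n-f,\ f_n-f+\varepsilon_nu_n\wedge u_n\ra\to0 .$$
The Minkowski product is positive definite on two-forms annihilated by $V$, and $\iota_V(f_n-f)\to0$ in $L^2$. The div-curl estimate and the Sobolev inequality give
$$\|\chi\, u_n\wedge u_n\|_{L^2}\lesssim\|\chi u_n\|_{L^2L^4}+o(1)\lesssim\|\chi(f_n-f)\|_{L^2}+o(1).$$
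For small $\varepsilon_0$ it follows that $\chi(f_n-f)\to0$ in $L^2$.

On a given slice, $\bB_n/\varepsilon_n$ converges weakly to the spatial part of $f$. Also $(e_n-v\cdot p_n)/\varepsilon_n^2$ converges weakly to the corresponding density of $f$. By \eqref{square} and lower semicontinuity, $f_n\to f$ strongly on the slice.
\end{proof}

On overlapping balls, the transition functions between these gauges are bounded in $W^{1,4}$. They converge to transition functions between the limits, which are constant if $\varepsilon_\infty=0$. The local limits therefore patch to a connection. If $\varepsilon_\infty=0$ and $v=0$, they patch on any simply connected domain to a closed and coclosed two-form.

\subsection{A doubling inequality}
An almost static field cannot decay arbitrarily fast away from a cluster of bounded energy.

\begin{lemma}\label{lm:doubling}
Given $\E$, there are $K,\delta_0>0$ with the following property. Let $A$ be a solution on $[-\rho,\rho]\times B_{3\rho}$. Assume that its energy at $t=0$ is at most $\E$ in $B_{3\rho}$, and at most $\delta_0$ in $B_{3\rho}\setminus B_{\delta_0\rho}$. Then for every vector field $v$ with $|v|\le\delta_0$,
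$$\int_{\rho/2<r<\rho}e(0)\le K\Big(\int_{\rho<r<3\rho}e(0)+M\Big),\qquad M:=\sup_{0<s\le\rho}\frac1s\int_{-s}^s\int_{B_{3\rho}}|\bE+\iota_v\bB|^2 .$$
\end{lemma}

\begin{proof}
Fix $e_*>0$ much smaller than $\varepsilon_0^2$ and than the energy of every soliton. We treat $\E\le2e_*$ first, and then increase $\E$ in steps of $e_*/2$.

Take counterexamples with $\rho=1$, $K=n$ and $\delta_0=1/n$. If $\E\le2e_*$, put $x_n=0$ and $\lambda_n=0$. Otherwise we may assume that the energy exceeds $2e_*$. We then let $B_{\lambda_n}(x_n)$ be a smallest ball outside of which the energy at $t=0$ is at most $e_*$. In both cases $x_n\to0$ and $\lambda_n\to0$.

Let $\omega(\rho)$ be the energy at $t=0$ in $\{\rho<|x-x_n|<2\rho\}$. For one of the values $\rho_*=6/5$ and $\rho_*=3/5$, we have $\omega(\rho_*)+M=o(\omega(\rho_*/2))$. In particular $M\to0$. So every rescaling at time zero satisfies $\bE\to0$ in $L^2_{loc}$.

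{\bf Step 1: Three annuli.}
Fix $K'=2\cdot4^i$ with $i\ge0$. Let $\rho_n$ be the largest radius of the form $2^{-j}\rho_*$, $j\ge0$, with $\omega(\rho_n/2)\le K'\omega(\rho_n)$. It exists because $\omega(\rho)\to0$ as $\rho\to0$. Then $K'\omega(2\rho_n)\le\omega(\rho_n)$ and $M=o(\omega(\rho_n))$.

We claim that $\liminf\omega(\rho_n)>0$. If not, rescale by $\rho_n$ and apply Lemma \ref{lm:compact} with $\varepsilon_n^2\sim\omega(\rho_n)$. We get a closed and coclosed form $f$ on $\{1/2<r<4\}$ with
$$\omega_f(1)=1,\qquad K'\omega_f(2)+\omega_f(1/2)/K'\le2 .$$
The eigenvalues of $*d$ on $S^3$ are integers. By the linear case of \eqref{cyl}, $\omega_f(\rho)=\sum_{k\in\mathbb Z}c_k\rho^{2k}$ with $c_k\ge0$. This is impossible, since $K'4^k+(K'4^k)^{-1}>2$ for every $k$.

The claim forces $\rho_n\to0$ and $\rho_n=O(\lambda_n)$. Indeed, if $\lambda_n=o(\rho_n)$, the rescalings by $\rho_n$ converge strongly away from the origin. The limit is a static solution of energy at most $2e_*$, so it is flat, contrary to the claim. This settles the case $\E\le2e_*$.

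{\bf Step 2: The scale $\lambda_n$.}
Rescale so that $B_{\lambda_n}(x_n)$ becomes $B_1$. By Lemma \ref{lm:compact}, the solutions converge to a static solution outside a finite set $P\subset\overline{B_1}$. Step 1 holds for every $K'$, so the curvature of the limit decays faster than every power. By (E2) the limit is flat. The claim of Step 1 now gives $\rho_n<2$ for each $K'$ and large $n$. So there is a radius $\rho\in[4,8]$ with
$$\omega(\rho)+M=o(\omega(\rho/2)).$$

Remove from $B_\rho$ small fixed balls around the points of $P$, and let $\varepsilon_n^2$ be the energy in what remains. Then $\varepsilon_n\to0$ and $\omega(\rho)+M=o(\varepsilon_n^2)$. By the minimality of $\lambda_n$, each point of $P$ carries energy at most $\E-e_*$. We may thus apply the induction hypothesis repeatedly around these points. It shows that the energy is $O(\varepsilon_n^2)$ on every compact subset of $B_{2\rho}\setminus P$.

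By Lemma \ref{lm:compact}, $F_n(0)/\varepsilon_n$ converges strongly there to a nonzero closed and coclosed form. This form vanishes for $\rho<r<2\rho$, which contradicts its analyticity.
\end{proof}

\section{Channel of energy inequality outside a thin cone}

In this section and the next, $A$ is a solution on $[-8,8]\times B_8$ with energy at most $\E$ on each slice. We assume that for some $T_0\in(0,1)$,
\begin{equation}\label{small}
\int_{\epsilon\max(|t|,T_0)<r<8}e(t)\,dx\le\epsilon^2\qquad(|t|\le8).
\end{equation}
We fix a small $\delta=\delta(\E)\le\delta_0/7$ and take $\epsilon\ll\delta$. Implicit constants may depend on $\E$ and $\delta$. The activity at the unit scale is measured by
$$\tau=\sup_t\int r\,e\,dx+\iint|\bE|^2\,dxdt .$$

\subsection{Reduction to one space dimension}
We regard the components of $F$ as forms on the unit sphere $S^3$, depending on $(t,r)$. Here $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2(S^3)$. Let $a$ and $\sigma$ be the restrictions of $A$ and $F$ to the sphere. For $Y$ in the span of $\partial_t,\partial_r$, let $F_Y$ be the restriction of $\iota_YF$. Put
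$$\alpha=F_L,\qquad\ua=F_{\uL},\qquad q=r^3F(\partial_t,\partial_r),$$
$$b=r\|\alpha\|^2,\quad\ub=r\|\ua\|^2,\quad c_\sigma=r^{-1}\|\sigma\|^2,\quad c_q=r^{-3}\|q\|^2,\quad c=c_\sigma+c_q .$$
Then $\se:=r^3\int_{S^3}e=(b+\ub+2c)/4$. Equation \eqref{YM} and the Bianchi identity give
\begin{gather}
D_Lq=r\,d_a^*\alpha,\qquad D_{\uL}q=-r\,d_a^*\ua,\label{gauss}\\
D_{\uL}(r^{1/2}\alpha)=-\tfrac12r^{-1/2}\ua-r^{-3/2}d_a^*\sigma-r^{-5/2}d_aq .\label{alpha}
\end{gather}
The conservation laws give
\begin{equation}\label{exactL}
\uL b+Lc=-(3c_q+c_\sigma)/r-\la\alpha,\ua\ra .
\end{equation}
The last term has no sign. We remove it by a correction of lower order.

Bars denote means over $S^3$. Let $\nabla_Y=Y+[\bar A_Y,\cdot\,]$ and $A_Y^\circ=A_Y-\bar A_Y$. A one-form on $S^3$ is the sum of a coexact and an exact part, marked by $co$ and $ex$. Let $\J$ be $1$ on the former and $-1$ on the latter. With $\Delta$ the Hodge Laplacian, put
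$$U=\tfrac14-\tfrac12\J,\qquad W=\Delta+U.$$
The eigenvalues of $W$ are $k^2-\frac14$, for integers $k\ge2$. In a gauge with $d^*a=0$, define
$$\psi=r^{1/2}a+r^{-1/2}d\Delta^{-1}(q-\bar q),\qquad\theta^2=\|a\|_{H^{1/2}}^2+r^{-2}\|q\|_{H^{-1/2}}^2,$$
$$\hat\alpha=r^{1/2}\alpha+\frac{\J\psi}{2r},\quad\hat b=\|\hat\alpha\|^2,\quad\hat{\ub}=\Big\|r^{1/2}\ua-\frac\psi{2r}\Big\|^2,\quad\hat c=c+\frac{\la U\psi,\psi\ra}{r^2}.$$

\begin{lemma}\label{lm:reduction}
For $\epsilon\max(|t|,T_0)\le r\le4$ there is a smooth gauge with $d^*a=0$ and
\begin{equation}\label{theta}
\theta\lesssim\epsilon,\qquad\theta^2\lesssim rc,\qquad|L\theta^2|\lesssim b+c,\qquad|\uL\theta^2|\lesssim\ub+c.
\end{equation}
In this gauge $\hat c\sim c$, $\hat c=r^{-2}\la W\psi,\psi\ra+O(\theta c+r^{-3}|\bar q|^2)$, and
\begin{gather}
\nabla_L\psi=\hat\alpha+O(\theta b^{1/2}),\qquad\J\nabla_{\uL}\psi=r^{1/2}\ua-\frac\psi{2r}+O(\theta\ub^{1/2}),\label{first}\\
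\big|\la\nabla_{\uL}\hat\alpha+r^{-2}W\psi,\phi\ra\big|\lesssim\frac\theta r\big(\ub^{1/2}\|\phi\|+c^{1/2}\|\phi\|_{H^1}\big)+\Big(\frac{b\ub}r\Big)^{1/2}\|\phi\|_{L^3}\label{second}
\end{gather}
for every one-form $\phi$. Moreover, up to errors $O(\Err+r^{-4}|\bar q|^2)$,
\begin{equation}\label{laws}
\uL\hat b+L\hat c=-2\hat c/r,\qquad L\hat{\ub}+\uL\hat c=2\hat c/r,
\end{equation}
where
$$\Err=\frac\theta r\Big(c+\big(b+r^{-2}\|\psi\|^2\big)^{1/2}\big(\ub+r^{-2}\|\psi\|^2\big)^{1/2}\Big).$$
\end{lemma}

\begin{proof}
Suppose first that $d^*a=0$ and $\theta$ is small. We use the embeddings $H^{1/2}\subset L^3$, $H^1\subset L^6$ and $H^1\cdot H^1\subset H^{1/2}$ on $S^3$. From $da=\sigma-a\wedge a$ we get $\|a\|_{H^1}\lesssim\|\sigma\|$. This gives $\theta^2\lesssim rc$, the statements about $\hat c$, and
\begin{equation}\label{psinorms}
\|\psi\|_{H^1}\lesssim rc^{1/2},\qquad\|\psi\|_{H^{1/2}}\lesssim r^{1/2}\theta .
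\end{equation}
In the identity $F_Y=\nabla_Ya-d_aA_Y^\circ$, the form $\nabla_Ya$ is coexact. Hence
$$\|A_Y^\circ\|_{H^1}\lesssim\|F_Y\|,\qquad\nabla_Ya=F_Y^{co}+O(\theta\|F_Y\|).$$
By \eqref{gauss},
\begin{equation}\label{dq}
\|\nabla_Lq-r\,d^*\alpha\|_{H^{-1}}\lesssim\theta r\|\alpha\|,\qquad\|\nabla_{\uL}q+r\,d^*\ua\|_{H^{-1}}\lesssim\theta r\|\ua\|.
\end{equation}
These estimates prove \eqref{first} and the last two bounds in \eqref{theta}. In particular $|\partial_r\theta^2|\lesssim\se$.

By \eqref{small}, each interval $[r,2r]$ contains a radius where $rc\lesssim\epsilon^2$. Apply (E1) on that sphere and continue the gauge in $r$. The bound on $\partial_r\theta^2$ keeps $\theta\lesssim\epsilon$, so the continuation never stops. The local gauges differ by functions of $(t,r)$ alone. They patch because the $(t,r)$ domain is contractible.

Let $\xi=\J\psi/2r$. By \eqref{first},
$$\nabla_{\uL}\xi=\tfrac12r^{-1/2}\ua-r^{-2}U\psi+O(\theta\ub^{1/2}/r).$$
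Adding \eqref{alpha} gives \eqref{second}, whose last term comes from $[A_{\uL}^\circ,r^{1/2}\alpha]$.

Next, $\uL(\hat b-b)=2\la\nabla_{\uL}\hat\alpha,\xi\ra+2\la r^{1/2}\alpha,\nabla_{\uL}\xi\ra$. By \eqref{first}, \eqref{second} and \eqref{psinorms}, we have up to the stated errors
\begin{align*}
2\la\nabla_{\uL}\hat\alpha,\xi\ra&=(c_q-c_\sigma)/r-r^{-3}\la U\psi,\J\psi\ra,\\
2\la r^{1/2}\alpha,\nabla_{\uL}\xi\ra&=\la\alpha,\ua\ra-2r^{-3/2}\la\alpha,U\psi\ra,\\
L(\hat c-c)&=2r^{-3/2}\la\alpha,U\psi\ra+r^{-3}\la U\psi,\J\psi\ra-2(\hat c-c)/r .
\end{align*}
The sum of these identities and \eqref{exactL} is the first law in \eqref{laws}. The second follows by time reversal.
\end{proof}

\subsection{Control of the errors}
Given $T\in[T_0,1]$, put
$$R(t)=\delta\sqrt{t^2+T^2},\qquad y=\frac r{R(t)},\qquad v=\frac{{\rm sgn}(t)\,x}{|t|+T}.$$
For $j\ge0$ with $2^jT\le1$, let $D_j=\{2^jT\le|t|+r+T<2^{j+1}T\}$ and $\Omega_j=D_j\cap\{y\ge1\}$. Thus $r\sim2^jT$ on $\Omega_j$. Define
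$$\Theta_j=\iint_{D_j}\big(\mathbf 1_{y\ge2}\,c+\mathbf 1_{2\le y\le7}\,\se\big)\frac{drdt}r,\qquad
\kappa_j=\iint_{D_j\cap\{y\le2\}}\frac{|\bE+\iota_v\bB|^2}{|t|+T}\,dxdt,$$
$$\N(T)=\sum_j(\Theta_j+\kappa_j),\qquad\nu_j=\sum_i2^{-|i-j|/2}(\Theta_i+\kappa_i)+(2^jT)^{1/2}\tau .$$
The sequence $\nu_j$ plays the role of Tao's frequency envelopes \cite{Tao}. It satisfies $\nu_i\le2^{|i-j|/2}\nu_j$ and $\sum\nu_j\lesssim\N(T)+\tau$.

The outgoing energy near the light cone is not part of $\N(T)$, since it persists through all larger scales and need not be summable. In the next lemma it only supplies the factor $\epsilon$.

\begin{lemma}\label{lm:bounds}
For small $\epsilon$ the following hold.
\begin{itemize}
\item[(i)] Given $y_0\in(0,1]$, if $\epsilon$ is small in terms of $y_0$, then each time slice of $D_j\cap\{y_0\le y\le6\}$ has energy $\lesssim_{y_0}\nu_j$.
\item[(ii)] On $\Omega_j$ we have $\|\psi\|^2\lesssim r\nu_j$. The integral of $b$ along any line $t-r={\rm const}$ in $\Omega_j\cap\{t\ge0\}$ is $O(\nu_j)$. The time reversed statement holds for $\ub$.
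\item[(iii)] $\iint_{\Omega_j}\Err\,drdt\lesssim\epsilon\nu_j$ and $\iint_{\Omega_j\cap\{y\le8\}}\se\,r^{-1}drdt\lesssim\nu_j$.
\item[(iv)] If $2^jT\le\frac18$, the energy in $D_j\cap\{t=0,\,y\ge3\}$ is $\lesssim\sum_{|i-j|\le1}\Theta_i+\epsilon\nu_j$.
\item[(v)] Let $q_T=|\bar q(0,\delta T)|$. Then $q_T\lesssim T\nu_0^{1/2}$, and $\big||\bar q|-q_T\big|\lesssim\epsilon r\nu_j^{1/2}$ on $\Omega_j$.
\end{itemize}
\end{lemma}

\begin{proof}
When $2^jT\sim1$, the energies and fluxes in question are $O(\tau)$ by the energy inequality, and $\tau\lesssim\nu_j$. So we need only discuss smaller scales.

(i) Fix $t$ and let $\rho=2.2R(t)$. We use Chebyshev's inequality and the weak type bound for the maximal function. They give a time $t'$ with $|t'-t|\le y_0R/4$ at which the right side in Lemma \ref{lm:doubling} is $\lesssim_{y_0}\nu_j$. Apply that lemma at time $t'$ with radii $\rho,\rho/2,\dots$, down to $y_0R/2$. This is allowed by \eqref{small}. The energy inequality transfers the bound to time $t$.

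(ii)--(iv) Let $\beta<\infty$ be the best constant in the bounds of (ii), over all $j$. By symmetry we work in $t\ge0$. Put $\rho=2^jT$ and $u=t-r$. By \eqref{theta}, the supremum of $\theta^2$ on a line $u={\rm const}$ in $\Omega_j$ is bounded by the integral of $b+c$ along that line in $\Omega_j\cup\Omega_{j+1}$. Hence
$$\int\sup\theta^2\,du\lesssim\rho(1+\beta)\nu_j .$$
The integral of $b+r^{-2}\|\psi\|^2$ along each line is $O(\beta\nu_j)$. By \eqref{small}, the integral of $\ub+r^{-2}\|\psi\|^2$ over $\Omega_j$ is $O(\rho\epsilon^2)$. Apply Cauchy--Schwarz along the lines and then in $u$. This gives
\begin{equation}\label{errbeta}
\iint_{\Omega_j}\Err\lesssim\epsilon(1+\beta)\nu_j .
\end{equation}

Let $\chi_1(t+r)$ equal $1$ on $D_j$ and vanish outside $D_{j-1}\cup D_j\cup D_{j+1}$. Let $\chi_2(y)$ vanish for $y\le2$ and equal $1$ for $y\ge3$. Multiply the first law in \eqref{laws} by $\chi_1\chi_2$ and integrate over $\{t\ge0,\ u\ge u_0\}$. Both boundary terms have the same sign, and $\uL\chi_1=0$. Therefore
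\begin{equation}\label{fluxest}
\int_{u=u_0,\,t\ge0}\chi_1\chi_2\,\hat b+\int_{t=0,\,u\ge u_0}\chi_1\chi_2(\hat b+\hat c)\lesssim\sum_{|i-j|\le1}\Theta_i+\epsilon(1+\beta)\nu_j .
\end{equation}
In $\{1\le y\le3\}$, the same integrals without cutoffs are $O(\nu_j)$ by (i) and the energy inequality.

By (i), \eqref{fluxest}, its time reversal and the Sobolev inequality in $r$, we have $\|\psi\|^2\lesssim r(1+\epsilon\beta)\nu_j$ on $\{t=0\}$ and on $\{y=1\}$. Every point of $\Omega_j\cap\{t\ge0\}$ lies on a line $u={\rm const}$ which starts from one of these sets. Along it, $|L\|\psi\||\lesssim\hat b^{1/2}+\epsilon\|\psi\|/r$. Thus
$$\|\psi\|\lesssim(1+\epsilon\beta)^{1/2}\sum_{i\le j}(2^iT\nu_i)^{1/2}\lesssim\big(r(1+\epsilon\beta)\nu_j\big)^{1/2}.$$
Since $b\lesssim\hat b+r^{-2}\|\psi\|^2$, we get $\beta\lesssim1+\epsilon\beta$, and so $\beta\lesssim1$. This proves (ii), (iv) and the first part of (iii).

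Each null line through $\{5\le y\le8\}$ crosses $\{2\le y\le5\}$ at a comparable scale. Testing \eqref{laws} with cutoffs which are constant along these lines for $5\le y\le8$, and decrease along them as they leave toward $y=2$, transfers the bound on $\se$. For the outer end of the lines we use \eqref{fluxest}, with $\{t\ge0\}$ replaced by $\{y\le8\}$ and $u_0$ averaged; the resulting boundary terms have a favorable sign or contain only $\hat c$, and the latter are controlled after averaging the outer boundary over $8\le y\le9$. This gives the second part of (iii).

(v) By \eqref{dq}, $|L|\bar q||\lesssim\epsilon(rb)^{1/2}$ and $|\uL|\bar q||\lesssim\epsilon(r\ub)^{1/2}$. Join a point of $\Omega_j$ to $(0,\delta T)$, first along a null line and then within $\{t=0\}$ or $\{1\le y\le6\}$. By (i), (ii) and (iv), the change of $|\bar q|$ at scale $i$ is $O(\epsilon2^iT\nu_i^{1/2})$. Summing over $i\le j$ gives the second bound. The first follows from the second, (i) and $|\bar q|^2\lesssim r^3c$.
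\end{proof}

\subsection{The virial inequality}
Fix a smooth $z(y)$ with $z=0$ for $y\le1$, $z=1$ for $y\ge8$, $z'>0$ in between, and $z\lesssim z'$ near $y=1$. Fix a smooth $\mu(y)$ supported in $[1,8]$, with $0<\mu\le\min(z,z')/20$ on $(1,8)$. We take $\mu$ to be a multiple of $z$ near $1$ and of $z'$ near $8$. Let $Z(y)$ be smooth, equal to $\int_1^ysz'(s)\,ds$ for $y\le3$ and to $0$ for $y\ge4$. Put
$$g=R'(t)Z(y),\qquad\zeta=\tfrac12(z_r+g_t)-\mu/R.$$
Write $\psi_t=\nabla_t\psi$, $\psi_r=\nabla_r\psi$, $\mathcal V=r^{-2}\la W\psi,\psi\ra$ and $\Lambda=\|\psi_t\|^2-\|\psi_r\|^2-\mathcal V$. Define
$$\mathfrak q(\psi)=z_r\|\psi_r\|^2+(g_r-z_t)\la\psi_t,\psi_r\ra-g_t\|\psi_t\|^2+\frac zr\mathcal V+\frac\mu R\Lambda+\frac12(\zeta_{tt}-\zeta_{rr})\|\psi\|^2,$$
and $\Vir_j(\psi)=\iint_{\Omega_j}\mathfrak q(\psi)\,drdt$.

For $y\le3$, the first three terms of $\mathfrak q$ add up to
$$\frac{z'}R\|\psi_r+yR'\psi_t\|^2-R''Z\|\psi_t\|^2,$$
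where $|R'|\le\delta$, $RR''\le\delta^2$ and $Z\lesssim\mu$. For $y\ge3$, the coefficients $g_r$, $g_t$ and $z_t$ are $O(\delta\mu/R)$, with an absolute constant. So for small $\delta$ there is $c_0>0$ with
\begin{equation}\label{coercive}
\mathfrak q(\psi)\ge\frac{c_0}r\big(\mu\|\psi_t\|^2+\mu\|\psi_r\|^2+z\mathcal V\big)-\frac C{r^3}\mathbf 1_{1\le y\le8}\|\psi\|^2 .
\end{equation}
By Lemma \ref{lm:bounds}, $|\Vir_j(\psi)|\lesssim\nu_j$.

For linear waves, $\Vir_j$ measures the energy sent along the light cones at scale $j$, in both time directions; see \eqref{virrad} below. The next theorem is thus our channel of energy inequality.

\begin{theorem}\label{th:channel}
We have $\sum_j\Vir_j(\psi)\lesssim\tau+\epsilon\,\N(T)+T^{-2}q_T^2$.
\end{theorem}

\begin{proof}
Let $\hat e=(\hat b+\hat{\ub}+2\hat c)/4$ and $\hat p=(\hat{\ub}-\hat b)/4$. Up to their errors, the laws \eqref{laws} say that
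$$\partial_t\hat e+\partial_r\hat p=0,\qquad\partial_t\hat p+\partial_r(\hat e-\hat c)=\hat c/r .$$
Consider the current
\begin{equation}\label{current}
\big(z\hat p-g\hat e,\ z(\hat e-\hat c)-g\hat p\big).
\end{equation}
Its divergence is $(z_t-g_r)\hat p+z_r(\hat e-\hat c)-g_t\hat e+z\hat c/r$. By Lemma \ref{lm:reduction}, this equals
$$\mathfrak q(\psi)+\zeta\Lambda-\tfrac12(\zeta_{tt}-\zeta_{rr})\|\psi\|^2$$
up to $O(\Err+r^{-4}|\bar q|^2+\epsilon\,\mathbf 1_{y\le8}\,\se/r)$. Take $\phi=\zeta\psi$ in \eqref{second} and integrate by parts. This shows that the two terms containing $\zeta$ form a divergence, up to errors of the same size.

Now integrate, with a cutoff at the unit scale. The cutoff costs $O(\tau)$. The errors are summed by parts (iii) and (v) of Lemma \ref{lm:bounds}.
\end{proof}

\subsection{Linear waves}
Let $P_k$ project onto the eigenvalues of $W$ below $k^2$. We consider solutions $\varphi=P_k\varphi$ of
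\begin{equation}\label{lin}
\varphi_{tt}-\varphi_{rr}+r^{-2}W\varphi=0
\end{equation}
on $\{y\ge1\}$, with $T=1$ or $T=0$, such that $\|\varphi\|\lesssim r^{3/4}$ for $r\ge1$. In this subsection $j$ has no upper bound, and it ranges over $\mathbb Z$ if $T=0$. The equation can be solved with $r$ as the time variable. So $\varphi$ extends uniquely to $\{r>0\}$, and the extension depends continuously on $\varphi$.

The radiation fields $G_\pm$ are the distributions defined by
\begin{equation}\label{volterra}
\begin{aligned}
\uL\varphi&=G_+(t-r)+\int_0^\infty(r^{-2}W\varphi)(t+s,r+s)\,ds,\\
L\varphi&=G_-(t+r)-\int_0^\infty(r^{-2}W\varphi)(t-s,r+s)\,ds.
\end{aligned}
\end{equation}

\begin{lemma}\label{lm:liouville}
If $G_\pm=0$, then $\varphi$ is a finite sum of homogeneous solutions of degrees $\frac12,-\frac12,-\frac32,\dots$. A nonzero term of degree $\frac12$ equals $r^{1/2}$ times a polynomial in $t/r$ of degree at least $2$.
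\end{lemma}

\begin{proof}
We work in $r\ge1$. By \eqref{volterra} and induction, $\|\partial_t^i\varphi\|\le C_ir^\lambda$ with $\lambda=\frac34-i$, and $\partial_t^i\varphi$ again satisfies \eqref{volterra} with $G_\pm=0$. Let $C_i$ be the best constant. Then $\|\partial_r\partial_t^i\varphi\|\le k^2C_ir^{\lambda-1}/(1-\lambda)$. For $i\ge1$ we integrate from $r=\infty$ and get
$$C_i\le\frac{k^2}{|\lambda|(1-\lambda)}\,C_i .$$
So $C_i=0$ for large $i$, and $\varphi$ is a polynomial in $t$.

On the eigenspace $W=l^2-\frac14$, its coefficients solve a triangular system of Euler equations with basic solutions $r^{1/2\pm l}$. The growth bound leaves only the homogeneous solutions with leading terms $t^ir^{1/2-l}$, $0\le i\le l$.
\end{proof}

We shall use three more quadratic quantities, with integrals taken against $r^{-1}drdt$:
\begin{align*}
\En_j(\varphi)&=\iint_{\Omega_j}\mathbf 1_{y\ge2}\,\mathcal V+\mathbf 1_{2\le y\le7}\big(\|\varphi_t\|^2+\|\varphi_r\|^2\big),\qquad
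\Ext_j(\varphi)=\iint_{\Omega_j\cap\{|t|<r/2\}}\mathcal V,\\
\Kin_j(\varphi)&=\En_j(\varphi^{ex})+\iint_{\Omega_j\cap\{2\le y\le7\}}\Big\|\Big(\varphi_t+\frac rt\varphi_r-\frac\varphi{2t}\Big)^{co}\Big\|^2 .
\end{align*}
For an interval $I=[j,j')$ of integers, the subscript $I$ means summation over $I$. We write $\partial\nu_I=\nu_j+\nu_{j'}$ and
$$\Rad_I(\varphi)=\frac14\int_{2^j<|u|<2^{j'}}\big(\|G_+\|^2+\|G_-\|^2\big)\,du .$$

Let $T=0$, and let $\nu_j$ be any positive sequence with $\nu_i\le2^{|i-j|/2}\nu_j$. We call $\varphi$ \emph{admissible} if, with a fixed constant and for all $j$,
\begin{equation}\label{adm}
\sup_{\Omega_j}\frac{\|\varphi\|^2}r+\iint_{\Omega_j\cap\{y\le8\}}\frac{\|\varphi_t\|^2+\|\varphi_r\|^2}r\,drdt+\iint_{D_j\cap\{y\le1\}}\frac{\|\varphi^{ex}\|^2}{r^2|t|}\,drdt\lesssim\nu_j .
\end{equation}

\begin{lemma}\label{lm:linear}
An admissible solution satisfies
\begin{equation}\label{virrad}
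\Vir_I(\varphi)=\Rad_I(\varphi)+O_k(\partial\nu_I).
\end{equation}
Moreover, given $k$ and $\eta>0$, there is $M$ such that
\begin{equation}\label{observe}
\begin{aligned}
\Kin_j(\varphi)&\le\eta\nu_j+M\,\Rad_{[j-M,j+M)}(\varphi),\\
\En_j(\varphi)&\le\eta\nu_j+M\,\Rad_{[j-M,j+M)}(\varphi)+M\,\Ext_j(\varphi).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The integrals in \eqref{volterra} are $O_k((2^{-j}\nu_j)^{1/2})$ on $\Omega_j$. Every line $t\mp r=u\ne0$ crosses $\{2\le y\le7\}$ at a scale comparable to $|u|$. Hence
$$\int_{|u|\sim2^j}\|G_\pm\|^2\lesssim_k\nu_j,\qquad\int_{0<|u|<2^j}\|G_\pm\|\lesssim_k(2^j\nu_j)^{1/2}.$$
Since $\varphi$ is locally bounded, a singular part of $G_\pm$ at $u=0$ would be a constant jump of $\varphi$ across the light cone. There is no such jump, because $\varphi\to0$ at the vertex by \eqref{adm}.

For solutions of \eqref{lin}, the computation in Theorem \ref{th:channel} is exact. So $\mathfrak q(\varphi)$ is the divergence of a current, which agrees with \eqref{current} for $y\ge8$. In that region its flux through $\{t+r=s,\ t>0\}$ is $\frac14\int(\|\uL\varphi\|^2-\mathcal V)\,du$.

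Average over $s\sim2^j$. By \eqref{adm} and the bounds above, we make an error $O_k(\nu_j)$ if we drop the region $y\le8$, drop $\mathcal V$, replace $\uL\varphi$ by $G_+$, and integrate over $|u|<2^j$. The same holds for $t<0$ with $G_-$. Subtracting the fluxes at the two ends of $I$ gives \eqref{virrad}. The contributions of small $|u|$ may be infinite, but they cancel line by line, since $L\|\uL\varphi\|^2=-2r^{-2}\la W\varphi,\uL\varphi\ra$ is locally integrable.

Suppose that \eqref{observe} fails with $M\to\infty$. By scaling we may take $j=0$ and $\nu_0=1$. Then $G_\pm\to0$ in $L^2_{loc}(\R\setminus\{0\})$ and in $L^1_{loc}(\R)$. By \eqref{volterra}, the solutions converge locally uniformly on $\{y\ge1\}$. Their derivatives converge in $L^2_{loc}$ away from the light cone.

The limit $\varphi$ has $G_\pm=0$ and is admissible for $\nu_j=2^{|j|/2}$. By Lemma \ref{lm:liouville} and the first term of \eqref{adm}, it is homogeneous of degree $\frac12$. The last integral in \eqref{adm} then diverges unless $\varphi^{ex}=0$. Thus $\Kin_0(\varphi)=0$. If also $\Ext_0(\varphi)=0$, then $\varphi=0$. In either case we have a contradiction.
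\end{proof}

\subsection{Absence of radiation}
We now combine Theorem \ref{th:channel} with the linear theory.

\begin{proposition}\label{pr:norad}
Consider a sequence of solutions satisfying \eqref{small}, with $\epsilon\to0$ and $T\to0$. Let $N=N_n>0$ satisfy $\tau=o(N)$ and $\N(T)\lesssim N$. Assume that either $N\to\infty$, or
\begin{equation}\label{growth}
T/T_0\to\infty\quad\text{and}\quad\limsup_n\N(\lambda T)/N\lesssim\lambda^{-3/2}\ \text{ for }0<\lambda\le1 .
\end{equation}
Then:
\begin{itemize}
\item[(a)] $\Theta_j=o(N)$ for each fixed $j$;
\item[(b)] $\mathcal K:=\sum_j\iint_{D_j\cap\{2\le y\le7\}}|\bE+\iota_v\bB|^2\,r^{-1}dxdt=o(N)$;
\item[(c)] if $\int_{r>T}e(0)\,dx=o(N)$, then $\sum_j\Theta_j=o(N)$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1: Reductions.}
We first check that $q_T^2=o(T^2N)$. If $N\to\infty$, this follows from $\theta\lesssim\epsilon$. Otherwise, Lemma \ref{lm:bounds}(v) with $\lambda T$ in place of $T$ gives
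$$q_T^2\lesssim T^2(\lambda^2+\epsilon^2)(\N(\lambda T)+\tau),$$
and we let $\lambda\to0$ in \eqref{growth}. Therefore
\begin{equation}\label{total}
\sum_j\iint_{\Omega_j}r^{-4}|\bar q|^2\,drdt=o(N),\qquad\sum_j\Vir_j(\psi)\le o(N).
\end{equation}

We may assume that $\nu_j/N\to\nu_j^\infty$ for each $j$. The limits are summable. Choose $j_-\to\infty$ so slowly that $\sum_{j\le j_-}|\nu_j/N-\nu_j^\infty|\to0$.

If $2^jT$ is bounded below, then $\Theta_j+\kappa_j\lesssim\tau$. It follows that $\nu_j=o(N)$ for such $j$. So we can choose $j_+>j_-$ with $2^{j_+}T\to0$ and $\sum_{j\ge j_+}\nu_j=o(N)$. Let $I_*=[j_-,j_+)$. Then $\partial\nu_{I_*}=o(N)$.

{\bf Step 2: Linear limits.}
Take any sequence $j\in I_*$. Rescale by $2^jT$ and divide $\psi$ by $\nu_j^{1/2}$. By Lemma \ref{lm:bounds}, the result is locally bounded in $L^2_{t,r}H^1$ on the half plane $r>0$. Let $\psi_\infty$ be a weak limit. We claim that it solves \eqref{lin}.

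The connection $\bar A$ on the $(t,r)$ plane has curvature $r^{-3}\bar q-\overline{[A_t^\circ,A_r^\circ]}$. On compact sets this is $O(c^{1/2}+(b\ub)^{1/2})$. Use the remaining gauge freedom to arrange that $\bar A_{\uL}=0$, and that $\bar A_L=0$ on a line $t-r=-\rho_n$, where $\rho_n\to\infty$ slowly. The integrals of $\ub$ along the lines $t+r={\rm const}$ are bounded by the energy, and $b+c\to0$ in $L^1_{loc}$. Integrating the curvature along these lines gives $\bar A_L\to0$ in $L^2_{loc}$.

In $L^2_{loc}$ we have $\theta,c^{1/2}=O(\nu_j^{1/2})$ and $\se^{1/2}=O(\epsilon)$. Also $b^{1/2}=O(\nu_j^{1/2})$ for $t\ge0$, and $\ub^{1/2}=O(\nu_j^{1/2})$ for $t\le0$. So the errors in \eqref{first} and \eqref{second} are $O(\epsilon\nu_j^{1/2})$ in $L^1_{loc}$. This proves the claim.

Each $\varphi_k=P_k\psi_\infty$ is admissible for the limit of the normalized envelopes. The first two bounds in \eqref{adm} come from Lemma \ref{lm:bounds}. The third comes from $\kappa_j$, because the radial component of $\bE+\iota_v\bB$ is $r^{-3}q$.

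Multiply $\varphi_k$ by $\nu_j^{1/2}$ to undo the normalization, and write $\psi=\varphi_k+(\psi-\varphi_k)$. The derivatives of the remainder are understood as $\nabla\psi-\partial\varphi_k$. Let $I=[j,j+l)$ with $l$ fixed. By weak convergence and the orthogonality of the eigenspaces, the cross terms in $\Vir_I$ are $o(\nu_j)$. By Rellich's theorem, $P_k\psi-\varphi_k=o(\nu_j^{1/2})$ in $L^2_{loc}(\{1\le y\le8\})$. So the last term of \eqref{coercive}, applied to $\psi-\varphi_k$, contributes $O(k^{-2}\nu_I)+o(\nu_j)$. Together with \eqref{virrad}, this gives for large $n$
\begin{equation}\label{split}
\Rad_I(\varphi_k)+c_1\En_I(\psi-\varphi_k)\le\Vir_I(\psi)+Ck^{-2}\nu_I+C_k\,\partial\nu_I .
\end{equation}
The constants $c_1>0$, $C$ and $C_k$ do not depend on $l$.

{\bf Step 3: The scales in $I_*$.}
Given $\eta>0$, choose $k$ with $k^{-2}\le\eta$. Take $M$ from Lemma \ref{lm:linear}, and then $k'\ge k$ with $M^2k'^{-2}\le\eta$. We bound $\En_I(\psi-\varphi_k)$ by \eqref{split}. We bound $\Rad_I(\varphi_k)\le\Rad_I(\varphi_{k'})$ by \eqref{split} with $k'$ in place of $k$. Summing \eqref{observe} over $I$, we obtain
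\begin{align*}
\Kin_I(\psi)&\le K\,\Vir_I(\psi)+C\eta\,\nu_I+K'\partial\nu_I,\\
\En_I(\psi)&\le K\,\Vir_I(\psi)+K\,\Ext_I(\psi)+C\eta\,\nu_I+K'\partial\nu_I .
\end{align*}
Here $K\ge1$ and $K'$ depend on $\eta$ but not on $l$. The sequence $j$ was arbitrary, so for large $n$ these bounds hold for all $j\in I_*$.

Take $l\ge K'/\eta$, sum over $j\in I_*$ and divide by $l$. The indices within distance $l$ of the ends of $I_*$ contribute $o(N)$. Thus
\begin{equation}\label{far}
\begin{aligned}
\Kin_{I_*}(\psi)&\le K\,\Vir_{I_*}(\psi)+C\eta N+o(N),\\
\En_{I_*}(\psi)&\le K\,\Vir_{I_*}(\psi)+K\,\Ext_{I_*}(\psi)+C\eta N+o(N).
\end{aligned}
\end{equation}
As $\eta$ is arbitrary, $\Vir_{I_*}(\psi)\ge-o(N)$. Then \eqref{total} gives
\begin{equation}\label{near}
\Vir_{[0,j_-)}(\psi)\le o(N).
\end{equation}

{\bf Step 4: The scales below $j_-$.}
We prove (a), together with
\begin{equation}\label{nearlower}
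\Vir_{[0,j_-)}(\psi)\ge-o(N).
\end{equation}
If $N\to\infty$, both are clear: $\nu_j\lesssim1$, so $\nu_j^\infty=0$.

Assume \eqref{growth}. Rescale by $T$ and divide $\psi$ by $N^{1/2}$. Lemma \ref{lm:bounds} applies with each $\lambda T$ in place of $T$. As in Step 2, we get a weak limit $\psi_\infty$ which solves \eqref{lin} on $\{r>\delta|t|\}$.

Now $R=\delta\sqrt{t^2+1}$, and every null line crosses $\{2\le y\le7\}$. So the radiation fields of $\varphi_k=P_k\psi_\infty$ lie in $L^2_{loc}(\R)$. The proof of \eqref{virrad} has no inner boundary term, and gives
$$\Vir_{[0,j)}(\varphi_k)=\frac14\int_{|u|<2^j}\big(\|G_+\|^2+\|G_-\|^2\big)+O_k(\nu_j^\infty).$$
Split $\psi$ as in Step 2 and let $j\to\infty$. Along a subsequence for which all the limits exist, we get for each fixed $i$
$$\frac14\int_\R\big(\|G_+\|^2+\|G_-\|^2\big)+c_1\lim_n\En_i(N^{-1/2}\psi-\varphi_k)\le\lim_n\frac{\Vir_{[0,j_-)}(\psi)}N+Ck^{-2}.$$
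Let $k\to\infty$. This proves \eqref{nearlower}. By \eqref{near}, it also shows that the radiation fields of every $\varphi_k$ vanish.

Since $\nu_j^\infty\to0$, Lemma \ref{lm:liouville} shows that $\varphi_k$ is a sum of homogeneous solutions of degree at most $-\frac12$. If $\varphi_k\ne0$, the integral of $\mathcal V/r$ over $\{r\ge2\delta\sqrt{t^2+\lambda^2}\}$ is at least a multiple of $\lambda^{-2}$ as $\lambda\to0$. This contradicts \eqref{growth}. So $\varphi_k=0$ for all $k$. The last display now gives $\En_i(\psi)=o(N)$. By Lemma \ref{lm:reduction},
\begin{equation}\label{compare}
\Theta_i\lesssim\En_i(\psi)+\iint_{\Omega_i}r^{-4}|\bar q|^2\,drdt,
\end{equation}
and (a) follows.

{\bf Step 5: Conclusion.}
By (a) and the choice of $j_\pm$, the sum of $\Theta_j$ over $j\notin I_*$ is $o(N)$. By \eqref{total} and \eqref{nearlower}, $\Vir_{I_*}(\psi)\le o(N)$. So \eqref{far} gives $\Kin_{I_*}(\psi)=o(N)$.

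On the scales in $I_*$ we have $v=x/t+o(1)$ for $2\le y\le7$. By \eqref{first} and \eqref{total}, $\mathcal K\lesssim\Kin_{I_*}(\psi)+o(N)$. This proves (b).

Finally, $\Ext_{I_*}(\psi)\lesssim\int_{r>T}e(0)\,dx$ by the energy inequality. So (c) follows from \eqref{far} and \eqref{compare}.
\end{proof}

\section{Morawetz estimates and applications}

We keep the notation of Section 3.

\begin{lemma}\label{lm:morawetz}
For $T\in[T_0,1]$,
$$\sum_j\kappa_j+\int_{r>T}e(0)\,dx\lesssim\int_{r<T}\frac{r^2}{T^2}\,e(0)\,dx+\big(\mathcal K\,\N(T)\big)^{1/2}+\tau .$$
\end{lemma}

\begin{proof}
Let $\chi=\chi(|v|)\in[0,1]$ equal $1$ for $|v|\le2\delta$ and $0$ for $|v|\ge4\delta$. Then $\chi=1$ for $y\le2$, and $d\chi$ is supported in $\{2\le y\le7\}$. For $t>0$ we have $X\chi=0$, and so
$$|\T^{\alpha\beta}X_\beta\,\partial_\alpha\chi|\lesssim|\bE+\iota_v\bB|\,|F|/r .$$
Let $\tilde\chi(x)$ be a fixed cutoff equal to $1$ on $B_4$, and put
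$$\mathcal M(t)=\int\big(\chi\gamma(e-v\cdot p)-\tilde\chi e\big)\,dx .$$
The integrand is $O(re)$ at $t=2$, so $|\mathcal M(2)|\lesssim\tau$. By \eqref{mor}, conservation of energy and Cauchy--Schwarz,
$$\int_0^2\!\!\int\frac{\chi\gamma\,|\iota_XF|^2}{t+T}\,dxdt\le\mathcal M(0+)+C\big(\mathcal K\,\N(T)\big)^{1/2}+C\tau .$$
Add the same inequality for negative times. The terms containing $p$ cancel, and
$$\mathcal M(0+)+\mathcal M(0-)=2\int(\chi\gamma-\tilde\chi)\,e(0)\le C\int_{r<T}\frac{r^2}{T^2}\,e(0)-2\int_{r>T}e(0)+C\tau .\qedhere$$
\end{proof}

The exterior energy appears here with a favorable sign. This is what controls the self-similar fields left over in Section 3.

\begin{theorem}\label{th:decay}
Given $\E$, there is $C$ such that for all sufficiently small $\epsilon$, assumption \eqref{small} implies
$$\N(T)+\int_{r>T}e(0)\,dx\le C\big((T_0/T)^{3/2}+\tau\big)\qquad(T_0\le T\le1).$$
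\end{theorem}

\begin{proof}
By Lemma \ref{lm:bounds}(iv), it suffices to bound $\N(T)$. Suppose that, along a sequence with $\epsilon\to0$,
$$\sup_{T_0\le T\le1}\frac{\N(T)}{(T_0/T)^{3/2}+\tau}\to\infty .$$
Each supremum is finite. Choose $T$ at which the quotient is at least half of it, and put $N=\N(T)$. Then
$$\tau+(T_0/T)^{3/2}=o(N),\qquad\N(\lambda T)\le2\lambda^{-3/2}N\quad(T_0/T\le\lambda\le1).$$
We have $T\to0$, since $\N(T)\lesssim\tau$ when $T$ is bounded below. Either $N\to\infty$ or $T/T_0\to\infty$. So Proposition \ref{pr:norad} applies. We claim that
\begin{equation}\label{moment}
\int_{r<T}\frac{r^2}{T^2}\,e(0)\,dx=o(N).
\end{equation}

This is clear if $N\to\infty$. Otherwise, the ball $r<T_0$ contributes $O((T_0/T)^2)=o(N)$. Consider the shell $2^{-i-1}T<r<2^{-i}T$, where $2^{-i}T\ge T_0$. Apply Lemma \ref{lm:bounds}(iv) with $2^{-i}T$ in place of $T$. It shows that the shell contributes $O(4^{-i}2^{3i/2}N)$, which is summable in $i$. For fixed $i$, Proposition \ref{pr:norad} also applies to $2^{-i}T$, with the same $N$. By its part (a), the contribution of the shell is $o(N)$. This proves \eqref{moment}.

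Lemma \ref{lm:morawetz} and Proposition \ref{pr:norad}(b) now give
$$\sum_j\kappa_j+\int_{r>T}e(0)\,dx=o(N).$$
By Proposition \ref{pr:norad}(c), $\sum_j\Theta_j=o(N)$. Thus $N=o(N)$, a contradiction.
\end{proof}

\section{Decomposition at a prescribed time}

\begin{proof}[Proof of Theorem \ref{th:local}]
The weak limit of $\T_n$ is symmetric, divergence free and supported on a timelike line. Test its divergence against functions which vanish on the line. This shows that it is the stress tensor of a point particle with velocity $\ell$ and some constant rest mass $m\ge0$. Its energy is $\gamma m$, where $\gamma=(1-|\ell|^2)^{-1/2}$.

In the rest frame of the particle, $|\bE_n|^2=(\T_n)_{jj}\to0$ in $L^1_{loc}$. After a fixed rescaling, the solutions in this frame are defined near $[-8,8]\times\overline{B_8}$, and $\tau_n\to0$.

Fix $\E>m$, and take $\epsilon\ll\varepsilon_0$ as in Theorem \ref{th:decay}. We argue by induction on $m$, in steps of $\epsilon^2/2$. If $m\le2\epsilon^2$, Lemma \ref{lm:compact} shows that the limit measure has no singular part. Then $m=0$, and the theorem holds with $J=0$.

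Let $m>2\epsilon^2$. In the original frame, let $B_{\lambda_n}(x_n)$ be a smallest ball which contains energy $\gamma(m-\epsilon^2/2)$ at $t=0$. Then $x_n\to0$ and $\lambda_n\to0$. Translate $x_n$ to the origin and pass to the rest frame. Let $T_n$ be the least $T_0$ for which \eqref{small} holds. Then $T_n>0$ and $T_n\to0$. We rescale by $T_n$.

{\bf Step 1: The limit is static.}
Let $\mathcal C$ be a compact subset of $\R^{1+4}$. Apply Theorem \ref{th:decay} with $T=MT_n$. For large $M$, the set $\mathcal C$ lies in $\{y\le2\}$, and $|v|\lesssim_{\mathcal C}1/M$ there. Hence in the rescaled variables
$$\iint_{\mathcal C}|\bE_n|^2\lesssim_{\mathcal C}M\big(M^{-3/2}+\tau_n\big)+M^{-2},\qquad\int_{r>M}e_n(0)\lesssim M^{-3/2}+\tau_n .$$
Let $n\to\infty$ and then $M\to\infty$. We find that $\bE_n\to0$ in $L^2_{loc}$. Thus $e_n(t)$ converges to a measure $e_\infty$ which does not depend on $t$, and its total mass is $m$.

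By Lemma \ref{lm:compact} and (E2), $e_\infty$ is the energy density of a static solution $Q$, possibly flat, plus finitely many atoms of masses $m_i$. The singular part of the limiting stress tensor is divergence free. So each atom is again a point particle at rest.

{\bf Step 2: The atoms are lighter.}
Condition \eqref{small} fails for $T_0=T_n/2$, and it can only fail at a time $|t|<T_n$. Therefore
\begin{equation}\label{spread}
e_\infty(\{0\})\le m-\epsilon^2 .
\end{equation}
Suppose that some $m_i>m-\epsilon^2/2$. In the original frame this atom has energy $\gamma m_i$, so $\lambda_n=o(T_n)$ by minimality. But then the origin is an atom of mass at least $m-\epsilon^2/2$, contrary to \eqref{spread}. So $m_i\le m-\epsilon^2/2$ for all $i$.

{\bf Step 3: Induction.}
Return to the original frame, still rescaled by $T_n$. Apply Lemma \ref{lm:compact} with $v=\ell$. On the slice $t=0$, the curvature converges to $F[Q_\ell](0)$ in local gauges. The convergence is strong in $L^2$ on compact sets which avoid the positions $X_i$ of the atoms.

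Choose $\rho_n\to0$ so slowly that two conditions hold. First, this convergence persists on $B_{1/\rho_n}\setminus\bigcup_iB_{\rho_n}(X_i)$. Second, the rescalings by $\rho_n$ around $(0,X_i)$ satisfy the hypothesis of the theorem with mass $m_i$.

By induction, the curvature in $B_{\rho_n}(X_i)$ is a multi-soliton up to $o_{L^2}(1)$. Its scales, and the distances of its centers from $X_i$, are $o(\rho_n)$. The energy outside $B_{1/\rho_n}$ tends to zero, since $e_\infty$ has mass $m$. We add these multi-solitons, and include $Q_\ell$ if it is not flat. The parameters are orthogonal by construction.
\end{proof}

The proof also shows that $m=\sum_jm(Q^j)$. In particular $m\in\Sigma$.

\section{Monotonicity and resolution for all times}

We prove both parts of Theorem \ref{th:main} together. Let $t_*=\infty$ or $t_*=0$, and let $\E$ bound the energy in the cone $\{r\le t\}$. This energy is monotone in $t$. So for fixed $M$, the flux through $\{r=t\}$ between the times $s/M$ and $Ms$ tends to zero as $s\to t_*$.

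Given $t_n\to t_*$, put $A_n=t_nA(t_n\,\cdot\,)$, and restrict $\T_n$ to the cone. Since the flux vanishes, a weak limit of these tensors is divergence free on $\{t>0\}$. The densities $e_n$ and $p_n$ converge on each slice, and their limits are weakly continuous in $t$.

The flux through each cone $t-r={\rm const}$ is at most $\E$. With $p_r=p\cdot x/r$, this gives
\begin{equation}\label{layer}
\frac1s\int_s^{2s}\int_{(1-d)t<r<t}(e-p_r)\,dxdt\lesssim d\,\E\qquad(0<d<1).
\end{equation}
Take $v=x/t$ in \eqref{mor}, and define the continuous function
$$H(s)=\frac1s\int_s^{2s}\int_{r<t}\gamma(e-v\cdot p)\,dxdt .$$
We have $e-v\cdot p\le(1-|v|)e+(e-p_r)$. By \eqref{layer}, the layer $1-|v|<d$ contributes $O(d^{1/2}\E)$ to $H$. Hence $H$ is bounded, and $H(\lambda t_n)$ converges locally uniformly to some $H_\infty(\lambda)$.

Apply \eqref{mor} to $A_n$ with a small $T>0$. Let $n\to\infty$, so that the lateral flux disappears. Then let $T\to0$, using \eqref{layer} again. We find that $H_\infty$ is nonincreasing, and that
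\begin{equation}\label{drop}
\limsup_n\iint_{\mathcal C}|\iota_XF_n|^2\lesssim_{\mathcal C}H_\infty(\lambda_1)-H_\infty(\lambda_2)
\end{equation}
for every compact $\mathcal C\subset\{r<t,\ 2\lambda_1<t<\lambda_2\}$.

\begin{lemma}\label{lm:rays}
Let $t_1\ge0$, and suppose that $\iota_XF_n\to0$ in $L^2_{loc}(\{r<t,\ t>t_1\})$. In this region the limit of $e_n$ is supported on finitely many rays $x=\ell_it$. Moreover $H_\infty(\lambda)\in\Sigma$ for $\lambda>t_1$.
\end{lemma}

\begin{proof}
In the limit, $\T^{\alpha\beta}X_\beta=-\mathfrak m X^\alpha$, where $\mathfrak m$ is the limit of $e_n-v\cdot p_n$. By \eqref{mor}, $\mathfrak mX$ is divergence free. So $\mathfrak m(t)$ is the dilate of a fixed measure on the unit ball.

Suppose that this measure has an atom at $\ell_i$. Rescale slowly around a point of the ray $x=\ell_it$, and apply Theorem \ref{th:local}. It shows that the ray carries a particle of mass $m_i\in\Sigma\setminus\{0\}$. By (E2) there are only finitely many such rays.

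Away from these rays, Lemma \ref{lm:compact} gives strong convergence to a self-similar solution. We show that it is flat; the nonexistence of finite energy self-similar solutions goes back to \cite{OT}. The solution is the pullback of a Yang--Mills connection on hyperbolic space minus a finite set. By conformal invariance, it solves the Euclidean equation in the Poincar\'e ball $\{|\xi|<1\}$ minus this set. Let $f$ be its curvature there.

The energy flux through a hyperboloid is at most $\E$. Hence
\begin{equation}\label{weighted}
\int_{|\xi|<1}\frac{|f|^2}{1-|\xi|}\,d\xi<\infty .
\end{equation}
By (E2), $|f|\lesssim(1-|\xi|)^{-3/2}$ near the boundary. Use \eqref{cyl} with $s=\log|\xi|$. Put $\phi=f_1\pm f_2$ and $h(s)=\|\phi\|^2$. Then
$$h'=\pm2\la *d_a\phi,\phi\ra,\qquad h''=4\|{*d_a\phi}\|^2+O(|s|^{-3/2}h).$$
By Cauchy--Schwarz, $(\log h)''\ge-C|s|^{-3/2}$ wherever $h>0$. If $h$ is positive at some point near $s=0$, two integrations show that it stays bounded below up to $s=0$. This contradicts \eqref{weighted}. So $f$ vanishes near the boundary, and then everywhere by analyticity.

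Only the particles remain, and $H_\infty(\lambda)=\sum_im_i$.
\end{proof}

\begin{lemma}\label{lm:limit}
$H(s)$ converges as $s\to t_*$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{Sigma}, we can choose $h_1<h_2$ strictly between the lower and upper limits, with $h_1\notin\Sigma$. There are intervals $[t_n,t_n']$ tending to $t_*$ on which $H\ge h_1$, with $H(t_n)=h_1$ and $H(t_n')=h_2$.

Since $H_\infty$ is nonincreasing, $t_n'/t_n\to\infty$ and $H_\infty=h_1$ on $[1,\infty)$. By \eqref{drop}, Lemma \ref{lm:rays} applies with $t_1=2$. It gives $h_1\in\Sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $t_n\to t_*$ be arbitrary. By Lemma \ref{lm:limit}, $H_\infty$ is constant. By \eqref{drop} and Lemma \ref{lm:rays}, the energy of $A_n$ in the open cone concentrates on finitely many rays $x=\ell_it$.

Apply Theorem \ref{th:local} at each point $(1,\ell_i)$ and undo the scaling. If $d_n/t_n\to0$ slowly enough, we obtain $F(t_n)=S_n+o_{L^2}(1)$ in $\{r<t_n-d_n\}$. The total mass of the solitons is $\lim H$, which does not depend on the sequence.

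In the global case we also take $d_n\to\infty$. The energy in $\{r>t_n+d_n\}$ then tends to zero by the energy inequality. This proves \eqref{res}. In this case \eqref{layer} also holds in the layer $t<r<(1+d)t$, and we may use the unrestricted densities below.

By \eqref{layer}, the limit of $e_n-p_{r,n}$ gives no mass to the light cone. It therefore vanishes in a neighborhood of the cone. By weak continuity in time, it vanishes there on the slice $t=1$ as well. This is \eqref{outgoing}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CHS1} X. Chen, J. Holmer, S. Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.
\bibitem{CHS2} X. Chen, J. Holmer, S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in space dimension 6}, Vietnam J. Math. 52 (2024).
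\bibitem{CKS} R. C\^ote, C. Kenig, W. Schlag, \emph{Energy partition for the linear radial wave equation}, Math. Ann. 358 (2014).
\bibitem{DK} S. Donaldson, P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.
\bibitem{DJKM1} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
\bibitem{DJKM2} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018).
\bibitem{FM} P. Feehan, M. Maridakis, \emph{\L ojasiewicz--Simon gradient inequalities for coupled Yang--Mills energy functions}, Mem. Amer. Math. Soc., arXiv:1510.03815.
\bibitem{Gr} R. Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. 352 (2017).
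\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025).
\bibitem{JLS} J. Jendrej, A. Lawrie, W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow}, Forum Math. Pi 13 (2025).
\bibitem{JK} H. Jia, C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. 139 (2017).
\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for the critical Yang--Mills problem}, Adv. Math. 221 (2009).
\bibitem{KT} J. Krieger, D. Tataru, \emph{Global well-posedness for the Yang--Mills equation in $4+1$ dimensions. Small energy}, Ann. of Math. 185 (2017).
\bibitem{OT} S.-J. Oh, D. Tataru, \emph{The threshold conjecture for the energy critical hyperbolic Yang--Mills equation}, Ann. of Math. 194 (2021).
\bibitem{RR} P. Rapha\"el, I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).
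\bibitem{ST} J. Sterbenz, D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{U1} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem{U2} K. Uhlenbeck, \emph{Removable singularities in Yang--Mills fields}, Comm. Math. Phys. 83 (1982).
\bibitem{Ya} B. Yang, \emph{The uniqueness of tangent cones for Yang--Mills connections with isolated singularities}, Adv. Math. 180 (2003).
\end{thebibliography}

\end{document}
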